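\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathabx,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\HM}{\widecheck{\mathit{HM}}}
\newcommand{\HS}{\widecheck{\mathit{HS}}}
\newcommand{\SWF}{\mathit{SWF}}
\newcommand{\Pin}{\mathrm{Pin}(2)}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Floer Spectra of Plumbed 3-Manifolds]{On the Pin(2)-Equivariant Floer Spectra of Negative-Definite Plumbed 3-Manifolds}
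\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the Pin(2)-equivariant Seiberg--Witten Floer spectrum, and hence the Pin(2)-equivariant monopole Floer homology, of the boundary of every negative-definite plumbing tree. There is no restriction on the number of bad vertices. The answer is given by an explicit piecewise-affine family of Hermitian forms whose index is N\'emethi's weight function. For graphs with at most two bad vertices, we deduce a conjecture of Dai and closed formulas for all three Manolescu correction terms. In particular, $\alpha(-Y,\s)=\bar\mu(Y,\s)$ for these manifolds.
\end{abstract}
\maketitle

\section{Introduction}

This paper determines the Seiberg--Witten Floer spectrum, with its Pin(2)-action, for every 3-manifold bounding a negative-definite plumbing of spheres along a tree. These are the rational homology spheres that occur as links of normal surface singularities.

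Ozsv\'ath--Szab\'o \cite{OS} and N\'emethi \cite{Nem1} computed the Heegaard Floer homology when the tree has at most one bad vertex or, more generally, is almost rational. For this class, Dai \cite{Dai} computed the Pin(2)-equivariant monopole Floer homology; Seifert spaces were treated independently by Stoffregen \cite{Sto1}. Dai--Manolescu \cite{DM} then found the involutive Floer homology, and Dai--Sasahira--Stoffregen \cite{DSS} the Pin(2)-spectrum, again for almost-rational graphs. Zemke \cite{Zem} identified lattice and Heegaard Floer homology modulo two for all plumbing trees, but his theorem does not address the conjugation symmetry. To our knowledge, equivariant computations beyond the almost-rational class have been limited to connected sums (as in \cite{Sto2}) and individual examples. We remove the hypothesis on the graph.

\begin{thm}\label{main}
Let $Y$ be the boundary of a negative-definite plumbing tree $\Gamma$, and let $\s$ be a spin$^c$ structure on $Y$. Then $\SWF(Y,\s)$ is $S^1$-equivariantly equivalent to an explicit finite spectrum $\cX(\Gamma,\s)$ built over the lattice of $\Gamma$. If $\s$ is self-conjugate, the equivalence is $\Pin$-equivariant. In particular, $\cX(\Gamma,\s)$ computes the modules $\HS(\pm Y,\s)$ and the Manolescu correction terms.
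\end{thm}

The precise statement is Theorem \ref{precise}. With two bad vertices, the ranks and correction terms can be read from lattice cohomology and its involution $J$.

\begin{thm}\label{two}
Suppose that $\Gamma$ has at most two bad vertices and that $\s$ is self-conjugate. Then Conjecture 3.6 of \cite{Dai} holds, so the lattice with its involution determines $\HS(-Y,\s)$ as a graded group. Moreover,
\[
\alpha(-Y,\s)=\bar\mu(Y,\s),\qquad \beta(-Y,\s)=-[\delta_1],\qquad \gamma(-Y,\s)=-[\delta_0].
\]
Here $\delta_0$ is the largest $i$ for which the level set $S_i$ defined below is nonempty, $\delta_1$ is the largest $i$ for which it has a $J$-invariant component, and $[\,\cdot\,]$ rounds up to the next element of $-\bar\mu(Y,\s)+2\Z$, fixing elements of that set.
\end{thm}

We work directly with the Seiberg--Witten equations. Root the tree, and make each circle bundle in $Y$ very small compared with its parent. After a holonomy perturbation, we show that there are no irreducible solutions. The Floer spectrum is then determined by a family of Dirac operators, which we reduce to linear algebra on spaces of polynomials. The holomorphic description of monopoles on circle bundles goes back to Mrowka--Ozsv\'ath--Yu \cite{MOY}. Lin \cite{Lin2} and Lin--Lipnowski \cite{LL} compute Floer homology from a Dirac family in the absence of irreducibles, under a spectral gap hypothesis. The spectral sequence of Lemma \ref{leray} is modeled on that of Agrachev--Lerario \cite{AL} for quadratic inequalities.

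The next two subsections fix notation and list the results we quote. Section \ref{sec2} proves Theorem \ref{main}. Section \ref{sec3} proves Theorem \ref{two} and says what remains open. Homology has coefficients in $\F=\F_2$.

\subsection{Pin(2)-Equivariant Floer Homology}\label{floer}
Manolescu's spectrum $\SWF(Y,\s)$ \cite{Man1,Man2} is a desuspension of the Conley index of a finite-dimensional approximation to the Seiberg--Witten flow on the Coulomb slice. Reversing orientation gives the dual spectrum. Its $S^1$- and $\Pin$-equivariant Borel homologies are the monopole Floer homology $\HM(Y,\s)$ of \cite{KM} and the module $\HS(Y,\s)$ of \cite{Lin1}, by Lidman--Manolescu \cite{LM} and Pandit \cite{Pan} respectively.

We use two standard features of the construction; see \cite[Section 4]{Man1} and \cite[Chapter 6]{LM}. First, approximate trajectories in a bounded set converge to true ones. Hence a bounded set that is isolating for a compact family of such flows is isolating for their approximations, and the Conley index is constant in the family. Second, the compactness theorem for tame perturbations \cite[Section 10.7]{KM} allows us to perturb the functional without changing the spectrum. We only add terms $\int\varphi|\Psi|^2$, with $\varphi$ a smooth real function, and functions of finitely many periods of the connection whose derivatives of positive order are bounded.

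The group $\HS$ is a module over $\F[V,Q]/(Q^3)$. It has three infinite $V$-towers, with lowest gradings $2\alpha$, $2\beta+1$ and $2\gamma+2$. The Gysin sequence relating it to $\HM$ is an exact couple. Following \cite{Dai}, write $A'$ and $A''$ for its first two derived groups. A cyclic $\F[Q]$-summand of $\HS$ of length $a\in\{1,2,3\}$ contributes two generators to $\HM$, in its top and bottom gradings. They survive to $A'$ exactly when $a\ge2$, and to $A''$ exactly when $a=3$. Thus $\HM$, $A'$ and $A''$ determine $\HS$ as a graded group \cite[Theorem 3.3]{Dai}.

\subsection{Lattice Cohomology}\label{lattice}
Let $\Gamma$ have $n$ vertices and intersection matrix $M$, and put $m_u=M_{uu}$. A vertex is \emph{bad} if its valency exceeds $-m_u$. Let $L\subset\mathbb{R}^n$ consist of those $x$ for which $-2\sum x_u\mathrm{PD}[E_u]$ is the Chern class of an extension of $\s$ over the plumbing, where the $E_u$ are the spheres. This is a coset of $\Z^n$ on which $(Mx)_u\in m_u/2+\Z$. It divides $\mathbb{R}^n$ into unit cubes. Put
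\[
w(x)=\tfrac12x^TMx+\tfrac n8,\qquad\text{so that}\qquad w(x+e_u)-w(x)=\big(M(x+\tfrac12e_u)\big)_u .
\]
For $i\in w(L)+\Z$, let $S_i$ be the union of the cubes on whose vertices $w\ge i$. Lattice cohomology \cite{Nem1} is $\bigoplus_iH^*(S_i)$, with $H^p(S_i)$ placed in grading $-2i-p$. We quote two facts.
\begin{enumerate}
\item With at most two bad vertices, $H^p(S_i)=0$ for $p\ge2$ \cite{LN}.
\item Define the normalized Euler characteristic to be the Euler characteristic of the reduced part minus half the lowest grading of the tower. It is the same for lattice cohomology and for $\HM(-Y,\s)$. This is \cite[Theorem B]{Nem2}, together with \cite{Rus} and the graded isomorphism of Heegaard and monopole Floer homology \cite{KLT,Ram,CG}.
\end{enumerate}
If $\s$ is self-conjugate, then $J(x)=-x$ preserves $L$ and $w$. The cube centered at $0$ has constant weight $-\bar\mu(Y,\s)$, where $\bar\mu$ is the Neumann--Siebenmann invariant \cite[proof of Theorem 3.2]{Dai}.

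Choose $Z^\pm\in L$ with $\pm(MZ^\pm)_u\le-(n+|m_u|)$ for every $u$. Then $\pm Z^\pm_u>1$. Set $\Omega=\prod_u[Z_u^-,Z_u^+]$. If $Z'\ge Z^+$ is another lattice point, definiteness gives a vertex $u$ with $Z'_u>Z^+_u$ and $(M(Z'-Z^+))_u<0$. In a box with upper corner $Z'$, the weight then decreases along all $u$-edges ending on the face $x_u=Z'_u$, so that face can be collapsed. The same holds for lower corners. Hence $S_i\cap\Omega\subset S_i$ is a homotopy equivalence, and from now on we work inside $\Omega$.

\section{Pin(2)-Equivariant Floer Spectra of Plumbed 3-Manifolds}\label{sec2}

When $\s$ is self-conjugate, all choices below are made symmetrically under $J$. Families of operators then satisfy $jH_x=H_{-x}j$ for a quaternionic structure $j$, all constructions are $\Pin$-equivariant, and suspension by $2\C$ means suspension by $\mathbb{H}$.

\subsection{The Lattice Family}
For a continuous family $H=(H_x)_{x\in\Omega}$ of Hermitian forms on a finite-dimensional space $E$, let
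\[
\cN(H)=\{(x,\psi)\in\Omega\times S(E): H_x(\psi)<0\},
\]
and let $T(H)$ be the unreduced suspension of $\cN(H)$. A constant family with $d$ negative eigenvalues has index $\ind H=d$ and $T(H)\simeq S^{d\C}$. Write $\sim$ for equivalence up to formal suspension by multiples of $\C$. Since $\Omega$ is equivariantly contractible, a nondegenerate family is congruent to a constant one, and adding it to $H$ changes $T(H)$ only by a suspension.

Root $\Gamma$, and give the root a formal parent $o$ with $x_o=0$. Throughout, $v$ is the parent of $u$ and $u'$ runs over the children of $u$. The \emph{depth} of $u$ is its distance from the root. Let $L_u$ be the set of $u$-coordinates of lattice points, with $L_o=\Z$. The elements of $L_u+\frac12$ are the \emph{walls} of $u$. Starting from the leaves, choose $N_u^\pm\in L_u$ with $[Z_u^-,Z_u^+]\subset[N_u^-,N_u^+]$ and
\begin{equation}\label{window}
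\pm N_v^\pm\ \ge\ |m_u|N_u+\sum_{u'}N_{u'},\qquad\text{where } N_u=\max|N_u^\pm| .
\end{equation}
A wall of $u$ is \emph{low} if it lies in $[N_u^-,N_u^+]$, and \emph{high} otherwise. Put $N=\max N_u$ and $\epsilon=1/(2000n^2N)$. Label the vertices by the real numbers $p_u=20\epsilon,40\epsilon,\dots,20n\epsilon$. Let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices and $R=(1+i\sigma_1)/\sqrt2$. Conjugation by $R$ takes $(\sigma_1,\sigma_2,\sigma_3)$ to $(\sigma_1,-\sigma_3,\sigma_2)$.

For each vertex $u$ and each low wall $k$ of $u$, consider a pair of holomorphic functions on the upper half-plane of the form
\begin{equation}\label{fg}
\begin{aligned}
f&=(\text{polynomial})\cdot\textstyle\prod_{u'}(z-p_{u'})^{N^-_{u'}},&\quad f&=O(|z|^{-N_v^--m_uk-1}),\\
g&=(\text{polynomial})\cdot\textstyle\prod_{u'}(z-p_{u'})^{-N^+_{u'}},&\quad g&=O(|z|^{N_v^++m_uk-1}).
\end{aligned}
\end{equation}
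The bounds refer to $z\to\infty$, and we use principal branches. Expand at infinity and at $p_{u'}$, summing over walls $l$ of $v$ and $k'$ of $u'$:
\begin{align*}
f&=\sum_l f_l\,z^{-l-m_uk-\frac12}=\sum_{k'}f_{k'}\,\epsilon^{-k'}(z-p_{u'})^{k'-\frac12},\\
g&=\sum_l g_l\,z^{l+m_uk-\frac12}=\sum_{k'}g_{k'}\,\epsilon^{k'}(z-p_{u'})^{-k'-\frac12}.
\end{align*}
For low $l$ and $k'$, define vectors in $\C^2$ by
\[
\psi^0_{u,k,l}=R(f_l,\bar g_l),\qquad \psi^1_{u',k',k}=(f_{k'},\bar g_{k'}).
\]
When $u$ is the root, let $\psi^1_{u,k,l}$ be an arbitrary vector in $\ker(\sigma_2-\sgn l)$. Let $\cL$ be the complex vector space of all collections $(\psi^0,\psi^1)$ obtained in this way. In the self-conjugate case, $j$ sends $(k,l)$ to $(-k,-l)$ and acts on $\C^2$ by $(a,b)\mapsto(-\bar b,\bar a)$.

The residue theorem gives
\begin{equation}\label{res}
\sum_{u',k'}f_{k'}g_{k'}=\sum_lf_lg_l ,
\end{equation}
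and only low walls contribute. So $\cL$ is isotropic for $\ip{\sigma_1\psi^1}{\psi^1}-\ip{\sigma_1\psi^0}{\psi^0}$. Counting degrees with \eqref{window} shows that the low coefficients determine $f$ and $g$, and that $\cL$ is half-dimensional. Thus $\cL$ is Lagrangian.

Put $\mathbf m=\psi^1+\psi^0$ and $\mathbf d=\psi^1-\psi^0$, and let $\cM=\mathbf m(\cL)$. Let $\lambda_{u,k}(x)$ be the point of $[-1,1]$ nearest to $2(x_u-k)$. The \emph{lattice family} is
\begin{equation}\label{family}
\cH_x=\sum_{u,k,l}\big\langle i\sigma_1\mathbf d_{u,k,l}+\lambda_{u,k}(x)\,\sigma_2\mathbf m_{u,k,l},\ \mathbf m_{u,k,l}\big\rangle .
\end{equation}
Because $\cL$ is Lagrangian, this is a Hermitian form on $\cM$, and $i\sigma_1\mathbf d$ maps $\cL\cap\{\mathbf m=0\}$ isomorphically onto $\cM^\perp$. Its kernel is therefore identified with the solutions in $\cL$ of $\mathbf d=-\lambda\sigma_3\mathbf m$, that is, of
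\begin{equation}\label{kernel}
(1+\lambda_{u,k}\sigma_3)\psi^1_{u,k,l}=(1-\lambda_{u,k}\sigma_3)\psi^0_{u,k,l}.
\end{equation}

\begin{thm}\label{precise}
\leavevmode
\begin{enumerate}
\item[(a)] For $x\in L\cap\Omega$ the form $\cH_x$ is nondegenerate, and $\ind\cH_x-w(x)$ is a constant $d_0$.
\item[(b)] On each cube $\square\subset\Omega$, the index lies between its extreme values on the vertices. The space $\cN(\cH)|_\square$ deformation retracts to its fiber over a vertex of maximal weight, and each $S_i\cap\square$ is empty or contractible.
\item[(c)] $\SWF(Y,\s)\simeq\cX(\Gamma,\s):=\Sigma^{-d_0\C}\,T(\cH)$.
\end{enumerate}
\end{thm}

By (b), $\cX(\Gamma,\s)$ is a homotopy colimit of the spheres $S^{(\max_\square w)\C}$ over the cubes of $\Omega$.

\subsection{Tame Families}
We begin with two elementary lemmas. The first is the source of every strict inequality in the proof.

\begin{lem}\label{growth}
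Let $h\ge0$ be a function on the unit disk with $h^2$ smooth for $|z|>\frac12$ and $\frac1{2\pi}\Delta\log h\ge\mu$. Suppose that the signed measure $\mu$ has total mass $y$, and is the sum of a rotation-invariant measure supported in $|z|\le\frac12$ and a measure of total variation at most $4nN$ supported in $|z|\le28n\epsilon$. Then $I(r)=r\int h(re^{i\phi})^2d\phi$ satisfies
\[
\tfrac12rI'(r)\ge(y+\tfrac14)I(r)\qquad\text{for }\tfrac34\le r<1.
\]
\end{lem}

\begin{proof}
Let $\mathcal G$ solve $\Delta\mathcal G=2\pi\mu$ on $|z|\le r$ with zero boundary values. The Poisson kernel of a point $z_0$ near the origin differs from $1$ by at most $3|z_0|$. Hence $r\partial_r\mathcal G\ge y-336n^2N\epsilon\ge y-\frac14$ on $|z|=r$. The function $h^2e^{-2\mathcal G}$ is subharmonic, so its circular means are nondecreasing. Differentiating at radius $r$ gives the claim.
\end{proof}

\begin{lem}\label{finsler}
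Let $0=K_{-1}\subset K_0\subset\dots\subset K_d=K$ be finite-dimensional spaces. Let $\Theta_a$ be Hermitian forms on $K$ with $\Theta_a\le0$ on $K_a$ and $\Theta_a<0$ on $K_a\setminus K_{a-1}$. Then some positive combination of the $\Theta_a$ is negative definite.
\end{lem}

\begin{proof}
Given a combination that is negative definite on $K_{a-1}$, add a large multiple of $\Theta_a$. By compactness of the unit sphere, the result is negative definite on $K_a$.
\end{proof}

Call a family $H$ \emph{tame} if there is a smooth vector field $\nu$ on $\Omega$, nowhere pointing outward, such that $\partial_\nu H$ is continuous and is negative definite on every $\ker H_x$. This condition on $\nu$ is open and convex. So it suffices to find $\nu$ pointwise, and $\nu$ may be taken $J$-invariant. In finite dimensions, $\partial_\nu H-2CH^2<0$ for large $C$, so the semiflow
\begin{equation}\label{flow}
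\dot x=\nu,\qquad\dot\psi=-CH_x\psi
\end{equation}
strictly decreases $\ip{H_x\psi}{\psi}$ whenever $\psi\neq0$.

We also allow \emph{operator families}, in which $H_0$ is self-adjoint with compact resolvent and $H_x-H_0$ is a $C^1$ family of bounded operators. Call a finite-dimensional subspace $\iota:E\hookrightarrow L^2$ \emph{admissible} if $\left(\begin{smallmatrix}H_x&\iota\\ \iota^*&0\end{smallmatrix}\right)$ is invertible for all $x$. Large spectral subspaces of $H_0$ are admissible. For $e\in E$ there is then a unique $\psi$ with $H_x\psi\in E$ and $\iota^*\psi=e$, and we set $H^E_xe=H_x\psi$. This Schur complement has the same kernel as $H_x$, and the same derivative on that kernel. Define $T(H)=T(H^E)$.

\begin{lem}\label{tame}
\leavevmode
\begin{enumerate}
\item[(a)] Let $H$ be a finite-dimensional tame family. If $H'$ and $\partial_\nu H'$ are sufficiently close to $H$ and $\partial_\nu H$, then $T(H')\simeq T(H)$.
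\item[(b)] For a tame operator family, $T(H)$ is independent of $E$ up to $\sim$. It is constant along paths of tame families in which $H_0$ is norm-resolvent continuous and $H_x-H_0$ is continuous in $C^1$. It can also be computed from the compression of $H$ to a large spectral subspace of $H_0$, and that compression is tame.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Project \eqref{flow} to $\Omega\times S(E)$. For small $\delta$ it strictly decreases both $H$ and $H'$ on the set $\{|H|\le\delta\}$. The sets $\cN(H)$, $\cN(H')$ and $\{H<-\delta\}$ are forward invariant, and the first two flow into the third in bounded time. So all three are equivalent.

(b) Admissibility is open, and $H^E$ depends continuously, in $C^1$, on $H$ and $E$. By (a), $T(H^E)$ is locally constant. We may therefore perturb $E$ into a large spectral subspace $E'$. Then $H^{E'}$ is congruent to the sum of $H^E$ and a nondegenerate family. Finally, scale to zero the blocks of $H$ between $E'$ and its complement. As $E'$ grows, the operators on this path converge to $H$ in the norm-resolvent sense, so the path is tame.
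\end{proof}

\subsection{The Index of the Lattice Family}\label{index}

\begin{proof}[Proof of Theorem \ref{precise}(a) and (b)]
We first show that $\cH$ is tame. Fix $x\in\Omega$, and let $\hat x$ be the center of the open cube containing it. For a solution of \eqref{kernel}, put
\[
\zeta_{u,k,l}=\ip{\sigma_2\psi^0_{u,k,l}}{\psi^0_{u,k,l}}=\ip{\sigma_2\psi^1_{u,k,l}}{\psi^1_{u,k,l}}=\tfrac14(1-\lambda_{u,k}^2)\ip{\sigma_2\mathbf m_{u,k,l}}{\mathbf m_{u,k,l}} .
\]
This vanishes unless $k=\hat x_u$. If $u$ is a direction of the cube, then $\partial_u\cH$ is a positive multiple of $\zeta_u=\sum_{k,l}\zeta_{u,k,l}$ on the kernel. For every $v$ we have
\begin{equation}\label{fluxalg}
\sum_{u\text{ child of }v}\ \sum_{k,l}(\hat x_v-l)\,\zeta_{u,k,l}\le0 .
\end{equation}
For $v=o$ this is immediate. Otherwise, the imaginary part of \eqref{res} gives
\[
\sum_{u,k}\zeta_{u,k,l}=-\sum_{l'}\ip{\sigma_3\psi^0_{v,l,l'}}{\psi^0_{v,l,l'}},
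\]
and for $l\ne\hat x_v$ equation \eqref{kernel} puts $\psi^0_{v,l,l'}$ in $\ker(\sigma_3-\sgn(\hat x_v-l))$.

Let $K_a$ be the space of solutions whose functions $f,g$ vanish at all vertices of depth greater than $a$. Then $K_{-1}=0$, since $\sigma_2$ and $\sigma_3$ have no common eigenvector. Take a solution in $K_a$ and a vertex $u$ of depth $a$. Let $x'_{u'}$ be an element of $L_{u'}$ nearest to $\hat x_{u'}$. Since $\psi^0_{u'}=0$, equation \eqref{kernel} shows that $f$ and $g$ have orders at least $x'_{u'}$ and $-x'_{u'}$ at $p_{u'}$. Apply Lemma \ref{growth} to $|f|$ and $|g|$, and let $r\to1$:
\[
\sum_l\Big(-l-m_uk-\sum_{u'}x'_{u'}\Big)\big(|f_l|^2-|g_l|^2\big)\ \ge\ \tfrac14\sum_l\big(|f_l|^2+|g_l|^2\big).
\]
By \eqref{window} and \eqref{fg}, the terms on the left with $l$ high are nonpositive, so they can be dropped. For low $l$ we have $|f_l|^2-|g_l|^2=\zeta_{u,k,l}$. Put
\[
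y_u=m_u\hat x_u+\hat x_v+\sum_{u'}x'_{u'},\qquad \Theta_a=\sum_{\text{depth }u=a}y_u\zeta_u .
\]
Summing and using \eqref{fluxalg}, we find that the $\Theta_a$ satisfy the hypothesis of Lemma \ref{finsler}. So $\partial_\nu\cH$ is negative definite on the kernel for a vector $\nu$ tangent to the cube, where $\nu_u$ is a positive multiple of $y_u$ in each direction of the cube. In particular the kernel is zero at lattice points. A partition of unity gives a field $\nu$ that proves tameness, with $\nu_u=0$ near the hyperplanes $x_u\in L_u$.

For (b), choose a direction $u$ of $\square$ none of whose children is a direction of $\square$. On $\square$, the numbers $y_u$ lie between two consecutive integers, and on $u$-edges they are the increments of $w$. Say that they are nonnegative; the other case is symmetric. Since $\cH$ is affine on $\square$, we may add a small positive constant to $\nu_u$. Then \eqref{flow} retracts $\cN(\cH)|_\square$ to the part over the upper $u$-face. The index is nondecreasing along this flow, which runs from the lower face to the upper one. Linear projection retracts $S_i\cap\square$ to its part in the upper face. Induction on dimension proves (b).

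For (a), consider an edge in direction $u$ with $\hat x_u=k$. Every other $\lambda$ equals $\pm1$, so each of the other equations \eqref{kernel} splits into one condition on $\psi^0$ and one on $\psi^1$. Write $\psi^a_{u,k,\cdot}=(\psi^a_+,\psi^a_-)$.

The conditions at the children confine $(f_l)$ to a subspace $C$ and $(\bar g_l)$ to $C^\perp$, where $\dim C^\perp=N_v^++m_uk+\sum x_{u'}$. Thus $\psi^0_-=iA_0\psi^0_+$, where $A_0$ is $+1$ on $C$ and $-1$ on $C^\perp$. The remaining equations confine $\psi^1$ to a Lagrangian. By nondegeneracy at both ends of the edge, it has the form $\psi^1_-=iA_1\psi^1_+$ with $A_1$ Hermitian and invertible. If $A_2$ is the diagonal matrix with entries $x_v-l$, then \eqref{fluxalg} says $A_1A_2+A_2A_1\le0$. So the segment from $A_1$ to $-A_2$ consists of invertible matrices, and $A_1$ has $N_v^+-x_v$ positive eigenvalues.

The kernel of $\cH$ along the edge is that of $\big(\frac{1+\lambda}{1-\lambda}\big)^2A_0-A_1$, where $\lambda=\lambda_{u,k}$. The two crossing forms are positive multiples of each other, and are definite by tameness. The index of $\cH$ therefore increases by
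\[
\ind A_0-\ind(-A_1)=m_uk+x_v+\sum_{u'}x_{u'},
\]
which is the increment of $w$.
\end{proof}

Adding a constant negative summand to $\cH$ makes $d_0$ as large as we wish without changing $\cX$. Put $\cN=\cN(\cH)$ and $\PP=\cN/S^1$. Dualize the cofibration $\cN_+\to S^0\to T(\cH)$. Since the action on $\cN$ is free, we get
\begin{equation}\label{dual}
\widetilde H^G_{-e}(\cX^*)\cong H^{e+2d_0-2}(\cN/G)\qquad(e\ge2-2d_0,\quad G=S^1\text{ or }\Pin).
\end{equation}
These are module isomorphisms, and the towers correspond to the image of $H^*(BG)$.

\begin{lem}\label{leray}
Up to quasi-isomorphism, $C^*(\PP)$ has an increasing filtration with quotients $C^*(S_i)$, shifted up by $2(i+d_0-1)$, for $i+d_0\ge1$. In the self-conjugate case this holds equivariantly, with $j$ inducing $J$. In particular, $\widetilde H^{S^1}_*(\cX^*)$ and lattice cohomology have the same normalized Euler characteristic.
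\end{lem}

\begin{proof}
The semialgebraic space $\PP$ is the homotopy colimit of the spaces $\PP|_\square$. By Theorem \ref{precise}(b), these are projective spaces of complex dimension $\max_\square w+d_0-1$. Map the homotopy colimit to the barycentric subdivision of $\Omega$. The odd Leray sheaves vanish. The sheaf in degree $2(i+d_0-1)$ is constant on the subcomplex spanned by the cubes meeting $S_i$, and is zero elsewhere. That subcomplex is equivalent to $S_i$, because the nonempty sets $S_i\cap\square$ are contractible. Take the Leray filtration.
\end{proof}

\subsection{Monopoles on a Stretched Plumbing}\label{monopoles}
Fix a smooth function $\chi$ of total variation at most $3$ which is $0$ on $[0,\frac18]$ and $1$ on $[\frac12,\infty)$, and which satisfies $\int_0^1\chi(r)\,dr/r=0$. For large $W$, let $\Sigma_u$ be the unit disk with holes of radius $\epsilon e^{-W}$ around the $p_{u'}$. Let $Y_u=\Sigma_u\times S^1$, with fiber angle $\theta_u$. Write $z=re^{i\phi}$ and $z-p_{u'}=\varrho e^{i\phi'}$. Glue the outer boundary of $Y_u$ to the corresponding hole of $Y_v$ by $\phi'=\theta_u-m_u\phi$ and $\theta_v=-\phi$. The formulas
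\[
\eta_u=d\theta_u-m_u\chi(r)\,d\phi,\qquad\eta_v=-\chi(r)\,d\phi,\qquad\eta_{u'}=\chi(\epsilon/\varrho)\,d\phi'\qquad\text{on }Y_u
\]
define global $1$-forms, extended by zero. With $\eta(x)=\sum x_u\eta_u$, we have $\int\eta(x)\wedge d\eta(x)=-4\pi^2x^TMx$. Give $Y_u$ the metric $|dz|^2+\eta_u^2$.

The \emph{neck} of $u$ is the region $\varrho\le\epsilon$ of $Y_v$ around $p_u$, with coordinate $t=W+\log(\varrho/\epsilon)\in[0,W]$. The \emph{extended neck} runs from $r=\frac34$ in $Y_u$ to $\varrho=\frac32\epsilon$ in $Y_v$. On it, the metric is conformal to
\begin{equation}\label{neck}
dt^2+\eta_u^2+B(t)^{-2}\eta_v^2,
\end{equation}
where $B=\epsilon e^{t-W}$ for $t\ge0$ and $B=1/r$ for $t<0$. Smooth $B$ on an interval $[-\delta,0]$, with $\delta\to0$ as $W\to\infty$, keeping the relation $d\log r=B\,dt$. This alters the metric on $\Sigma_u$ only conformally. The important point is that $\int B\,dt$ stays bounded while the neck becomes long. For the root, let $Y_o$ be a neck of the same form. Close it off by a fixed solid torus of the form \eqref{neck}, the \emph{cap}, at whose core $1/B$ vanishes.

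This defines a conformal structure on $Y$, and we choose a representative equal to \eqref{neck} on the necks. The Chern--Simons--Dirac functional is conformally invariant, so we may compute in whichever local metric is convenient.

Use the flat connection on $\det\s$ as a base point. On $Y_u$, spinors are pairs $(f,\bar g)$ of multivalued functions. The Fourier modes $e^{ik\theta_u}$ are indexed by the walls $k$ of $u$, and the monodromy around $p_{u'}$ is $e^{2\pi iL_{u'}}$. Indeed, the extension of $\s$ labeled by $x\in L$ has a connection that is flat away from the spheres, with meridional holonomies $e^{\pm2\pi ix_u}$. The rotation-invariant framing of the fiber contributes a further sign. Since $\Gamma$ is a tree, we may choose trivializations so that the change from the polar frame of $Y_u$ to that of $Y_v$ is exactly $R$.

Take Clifford multiplication to be $i\sigma_j$. For a real $1$-form $a$, put $P_j=i(\nabla_j-ia_j)$ and $D_a=\sum\sigma_jP_j$. On $Y_u$ we use the connection $\nabla$ induced from $\Sigma_u$. This changes the Riemannian Dirac operator by a real function that is independent of $W$ \cite[Section 5]{MOY}, which is one of the perturbations allowed in Section \ref{floer}. The functional is
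\[
\tfrac12\int a\wedge da+\tfrac12\int\ip{D_a\Psi}{\Psi}.
\]
Let $q(\Psi)$ be the $1$-form with components $q_j=\ip{\sigma_j\Psi}{\Psi}$, and let $\pi_u=\int\ip{q(\Psi)}{\eta_u}$.

\begin{prop}\label{nonlinear}
The following holds for all large $W$. Suppose that $c\in\Omega$, that $\Psi\ne0$, and that
\begin{equation}\label{sw}
D_a\Psi=0,\qquad *da+\tfrac12q(\Psi)=*d\eta(c).
\end{equation}
Then there is a vertex $u$ with $\pi_u\ne0$ such that either $|(Mc)_u|<n$ or $\pi_u\,(Mc)_u<0$.
\end{prop}

\begin{proof}
Take a sequence of solutions with $W\to\infty$; we pass to subsequences freely. Let $Y^0$ be the union of the regions $\{r\le\frac78,\ \varrho\ge\epsilon\}$ in the $Y_u$. Write $\Psi=\sqrt\tau\,\psi$ with $\|\psi\|_{L^2(Y^0)}=1$, and from now on write $q$ for $q(\psi)$. Let $Y_u^\infty$ be the product of $S^1$ with the open unit disk punctured at the $p_{u'}$. The Weitzenb\"ock formula and the maximum principle, applied with a cutoff function, bound $|\Psi|$ on compact subsets of $Y_u^\infty$. So $\tau$ and $c$ converge, and the connections converge smoothly on such subsets, modulo gauge.

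\emph{Step 1: identities.} On the extended neck of $u$, multiply spinors by $B^{-1/2}$. The Dirac operator becomes $i\sigma_1\partial_t+\sigma_2P_u+B\sigma_3P_v$, where $P_u$ and $P_v$ differentiate along the two fibers. Integrating over the torus at position $t$, define
\[
\rho_u=\|\psi\|^2,\quad\zeta_u=\ip{\sigma_2\psi}{\psi},\quad F_u=-\ip{\sigma_3P_u\psi}{\psi},\quad G_u=\ip{\sigma_2P_v\psi}{\psi}.
\]
The Dirac equation reads $\dot\psi=(-\sigma_3P_u+B\sigma_2P_v)\psi$. The curvature equation reads
\[
\big((da)_{uv},\,(da)_{vt},\,(da)_{tu}\big)=-\tfrac\tau2\,(q_1,\,q_2,\,Bq_3).
\]
It follows that $\ip{\sigma_1\psi}{\psi}$ is constant, and that
\begin{equation}\label{ode}
\begin{aligned}
\dot\rho_u&=2F_u+2BG_u,&\quad\dot F_u&=2\|P_u\psi\|^2+\tfrac\tau2B(\|q_1\|^2+\|q_3\|^2),\\
\dot\zeta_u&=2B\ip{P_v\psi}{\psi},&\quad\dot G_u&=2B\|P_v\psi\|^2+\tfrac\tau2(\|q_1\|^2+\|q_2\|^2).
\end{aligned}
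\end{equation}
On $Y_u$, write $D_a=D_\Sigma+\sigma_3P_3$, with $P_3$ along the fiber. Since $d\eta(c)$ is pulled back from $\Sigma_u$, the anticommutator of these two terms is $\frac\tau2(q_1\sigma_1+q_2\sigma_2)$. Green's formula for $D_\Sigma$, applied to $\sigma_3P_3\psi$ and $\psi$, gives
\begin{equation}\label{green}
F_u(0)-\sum_{u'}G_{u'}(0)=\mathcal E_u:=\int_{Y_u}2|P_3\psi|^2+\tfrac\tau2(q_1^2+q_2^2).
\end{equation}

\emph{Step 2: bounds.} The ends of the extended necks lie inside $Y^0$, so $\rho_u,F_u,G_u$ are bounded there. The monotone functions $F_u,G_u$ are therefore bounded throughout. So is $\rho_u$, since $\rho_u-2\int BG_u$ is convex. For the root, $F_u$ and $G_u$ tend to zero at the core of the cap, so they are nonpositive and $\rho_u$ decreases. Hence $\psi$ converges smoothly on compact subsets of the $Y_u^\infty$, and the limit is not identically zero.

Integrating $\dot\rho_u$ over $[0,W]$ gives $F_u(0)\le C/W$. With \eqref{green}, we obtain
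\begin{equation}\label{flux}
\mathcal E_v+\sum_{u\text{ child of }v}G_u(0)\le C/W
\end{equation}
for every $v$, where $\mathcal E_o=0$. Also $|\dot\zeta_u|^2\le2B\rho_u\dot G_u$, so
\begin{equation}\label{zeta}
|\zeta_u(t')-\zeta_u(t)|^2\le C\,\big(G_u(t')-G_u(t)\big)\int_t^{t'}B\qquad(t<t').
\end{equation}
Since $\pi_u/\tau=\int_0^W\zeta_u\,dt+O(1)$, the sequences $\pi_u/(\tau W)$ and $\zeta_u(0)$ have the same limit $\zeta_u^\infty$. By \eqref{zeta}, this is also the limit of $\zeta_u$ for the limiting spinor as $r\to1$.

\emph{Step 3: the deepest level.} Let $a_0$ be the greatest depth at which the limit is nonzero, and let $u$ be any vertex of that depth. For each child $u'$, the quantities $G_{u'}$, $\zeta_{u'}$ and $\ip{\sigma_1\psi}{\psi}$ tend to zero at $r=\frac34$. By monotonicity and \eqref{flux}, both $\mathcal E_u$ and $G_{u'}(0)$ tend to zero. Hence the total variation of $G_{u'}$ tends to zero, and by \eqref{zeta} so does $\zeta_{u'}$, along the whole neck.

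The limit $(f,\bar g)$ on $Y_u^\infty$ therefore satisfies $P_3\psi=0$ and $\tau fg=0$. If it is nonzero, it descends to the punctured disk, where $f$ and $g$ are holomorphic sections of dual line bundles. The bound on $\rho_{u'}$ gives $|f|,|g|\le C\varrho^{-1/2}$ near $p_{u'}$. The residue of $fg$ there vanishes, because its real and imaginary parts are multiples of $\ip{\sigma_1\psi}{\psi}$ and $\zeta_{u'}$. So for some $e_{u'}\in[-\frac12,\frac12]$, the sections $f$ and $g$ have orders at least $e_{u'}$ and $-e_{u'}$ at $p_{u'}$.

Away from zeros and punctures,
\[
\Delta\log|f|=-(da)_{12}=\tfrac\tau2(|f|^2-|g|^2)-d\eta(c)_{12},
\]
and $\Delta\log|g|$ has the opposite sign. Since $\tau fg=0$, the term containing $\tau$ is nonnegative in the equation for any section that is not identically zero. So Lemma \ref{growth} applies to $|f|$ and $|g|$, with the measures $\pm\mu$, where
\[
\mu=-\tfrac1{2\pi}d\eta(c)+\sum_{u'}e_{u'}\delta_{p_{u'}}\qquad\text{has mass}\qquad y_u=(Mc)_u+\sum_{u'}e_{u'}.
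\]
In the limit $F_u=0$, so $G_u=\frac12r\partial_r\rho_u$, and $\zeta_u=r\int(|f|^2-|g|^2)$. We conclude that
\begin{equation}\label{key}
G_u\ge y_u\zeta_u+\tfrac14\rho_u\qquad(\tfrac34\le r<1).
\end{equation}
The lemma also shows that $\rho_u$ stays away from zero as $r\to1$, unless $f=g=0$.

Finally, $G_u(0)\ge G_u|_r$ by monotonicity. Sum \eqref{key} over the vertices of depth $a_0$, use \eqref{flux}, and let $r\to1$. This gives $\sum y_u\zeta_u^\infty<0$. So $y_u\zeta^\infty_u<0$ for some $u$. Since $|y_u-(Mc)_u|\le n/2$, this vertex has the stated property far out in the subsequence. Hence there is no sequence of counterexamples.
\end{proof}

\subsection{The Dirac Family}
Write $D_x=D_{\eta(x)}$ for $x\in\Omega$. On the Fourier mode $k$ of $Y_u$ we have $P_3=x_u-k$. On the neck of $u$, the modes are indexed by pairs $(k,l)$ of walls of $u$ and $v$. For $s\in[0,1]$, define $D^s_x$ by two modifications.
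\begin{enumerate}
\item On the low modes of each $Y_u$, including $Y_o$, multiply the term $\sigma_3P_3$ by $s$. On the cap, multiply $\sigma_2P_u$ by $s$ when $k$ is low.
\item At $t=0$, change the matching condition for the modes in which exactly one of $k,l$ is high. Let $\Pi^\pm$ be the eigenprojections of $-\sgn(x_u-k)\sigma_3$ if $k$ is high, and of $\sgn(x_v-l)\sigma_2$ if $l$ is high. Require
\[
\Pi^+\psi(0^-)=s\,\Pi^+\psi(0^+),\qquad\Pi^-\psi(0^+)=s\,\Pi^-\psi(0^-).
\]
\end{enumerate}
On the affected modes, $\Pi^\pm$ are the spectral projections of the tangential operator, up to a bounded change of that operator. So (2) is a continuous path of self-adjoint elliptic boundary conditions \cite{BB}, independent of $x$. It runs from the Atiyah--Patodi--Singer condition at $s=0$ to continuity at $s=1$. Thus $D^s$ is a path of operator families as in Lemma \ref{tame}, with $D^1=D$.

\begin{prop}\label{linear}
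For large $W$, every $D^s$ is tame, with a field $\nu$ such that $\nu_u=0$ whenever $x_u$ is within $\frac14$ of $L_u$. Moreover, every nonzero element of $\ker D^s_x$ has a nonzero low mode on some $Y_u$ with $u\ne o$.
\end{prop}

\begin{proof}
Let $W\to\infty$, with $(s,x)$ converging. It suffices to find, along a subsequence, a vector $\nu$ that works at $(s,x)$ and has $\nu_u=0$ unless $\lim x_u$ is a wall. We follow the previous proof with $\tau=0$, one Fourier mode at a time.

Keep the definitions of $\rho,\zeta,F,G$. Modification (1) inserts factors of $s$ on the right sides of \eqref{ode} and \eqref{green}. It does not affect the term $\sigma_2P_u$ for $0\le t\le W$. Under modification (2), the quantity $\|\Pi^+\psi\|^2-\|\Pi^-\psi\|^2$ jumps upward by at least the absolute value of the jump in $\rho$. The bilinears of the other two Pauli matrices do not jump. So $F$ and $G$ remain monotone in each mode and control the jumps of $\rho$. Also $\zeta$ jumps only when $l$ is high, and then in the direction $\sgn(x_v-l)$. Step 2 therefore goes through in each mode, with $0$ read as $0^+$, and the bounds are summable over modes.

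In particular, the unit ball of the kernel is precompact in $L^2(Y^0)$, uniformly in $W$. So the kernels converge to a finite-dimensional space $K$ of spinors on the $Y_u^\infty$. The forms $W^{-1}\partial_uD^s$ converge to forms $\zeta^\infty_u=\sum_k\zeta^\infty_{u,k}$ on $K$. The bound on $F_u$ bounds $\int_0^W\|P_u\psi\|^2$, so $\zeta^\infty_{u,k}=0$ unless $k=\lim x_u$.

Let $K_a\subset K$ consist of the limits that vanish at depths greater than $a$. Let $u$ have depth $a$. As in Step 3, $\mathcal E_u\to0$ on $K_a$. So the high modes of the limit vanish, which proves the last assertion. Each low mode $k$ consists of holomorphic sections $f,g$, and $fg$ has no residues. Boundedness on the child necks gives $f_{k'}=0$ for $k'<x_{u'}$ and $g_{k'}=0$ for $k'>x_{u'}$. If $x_{u'}$ is a wall $k'$, the linear functionals $f_{k'}$ and $g_{k'}$ have zero product on $K_a$, so one of them vanishes identically. Thus \eqref{key} holds for the mode $k$, with a constant
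\[
y_{u,k}=m_uk+x_v+\sum_{u'}x'_{u'}
\]
that is the same throughout $K_a$. Here $x'_{u'}$ is an element of $L_{u'}$ nearest to $x_{u'}$.

For high $l$, the number $x_v-l-y_{u,k}$ has the sign of $x_v-l$, by \eqref{window}. Hence $G-y_{u,k}\zeta$ jumps upward at $t=0$. Summing as before, the forms
\[
\Theta_a=\sum_{\text{depth }u=a}\ \sum_ky_{u,k}\,\zeta^\infty_{u,k}
\]
satisfy the hypothesis of Lemma \ref{finsler}. That lemma supplies $\nu$.
\end{proof}

\begin{prop}\label{reduce}
For large $W$, we have $T(D)\sim T(\cH)$.
\end{prop}

\begin{proof}
By Lemma \ref{tame} and Proposition \ref{linear}, $T(D)\sim T(D^0)$. The operator $D^0_x$ splits. One summand consists of the low modes of the $Y_u$ for $u\neq o$, together with the modes on $Y_o$ and the cap for which both $k$ and $l$ are low. The other summand is invertible by Proposition \ref{linear}, so we discard it.

On each neck mode with $k$ and $l$ low, the operator is
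\begin{equation}\label{interval}
i\sigma_1\partial_t+(x_u-k)\sigma_2\qquad\text{on }[0,W].
\end{equation}
Off these intervals, a solution in mode $k$ of $Y_u$ has the form $(e^hf,e^{-h}\bar g)$ with $f,g$ holomorphic and
\[
h=(m_uk+x_v)\int_0^r\chi(r')\frac{dr'}{r'}+\sum_{u'}x_{u'}\int_\varrho^\infty\chi(\epsilon/\varrho')\frac{d\varrho'}{\varrho'}.
\]
By the choice of $\chi$, $h$ vanishes at $r=1$ and at $\varrho=\epsilon$. The boundary conditions (2) at $s=0$ say exactly that $f$ and $g$ satisfy \eqref{fg}. A solution on the cap has boundary value in $\ker(\sigma_2-\sgn l)$. So the solutions off the intervals correspond bijectively to $\cL$, by their values $\psi^0,\psi^1$ at $t=0,W$.

Let $\mathcal D$ be the family \eqref{interval} with boundary condition $\cL$. An admissible subspace for $\mathcal D$ is then admissible for our summand, with the same Schur complement. Thus $\mathcal D$ is tame and $T(\mathcal D)\sim T(D)$.

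Rescale the intervals to $[0,1]$. Put $\xi=W(x_u-k)$ and $\lambda'=\tanh(\xi/2)$. Let $\ell(\xi)=\coth(\xi/2)-2/\xi\in(-1,1)$. For $s\in[0,1]$, consider
\[
\psi\mapsto i\sigma_1\dot\psi+s\xi\,\sigma_2\psi+\Big(\frac{2\lambda'}{1-\lambda'\ell(s\xi)}-s\xi\Big)\sigma_2\int_0^1\psi .
\]
At $s=1$ this is $\mathcal D$. Solving the equation directly shows that, for every $s$, the solutions on an interval are parametrized by $\mathbf m$ and satisfy $\mathbf d=-\lambda'\sigma_3\mathbf m$. By Green's formula, the derivative of the operator on a solution is $\frac12(\partial\lambda')\ip{\sigma_2\mathbf m}{\mathbf m}$. Neither depends on $s$, so the path is tame.

At $s=0$, the constant functions with values in $\cM$ form an admissible subspace. Indeed, the relevant $\psi$ are linear in $t$, and $i\sigma_1\mathbf d$ maps $\cL\cap\{\mathbf m=0\}$ isomorphically onto $\cM^\perp$. The Schur complement is a positive multiple of \eqref{family}, with $\lambda'$ in place of $\lambda$.

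Finally, reparametrize each unit interval $|x_u-k|\le\frac12$ by
\[
2(\tilde x_u-k)=\tanh\big(W(x_u-k)/2\big)\big/\tanh(W/4).
\]
As $W\to\infty$, the functions $\lambda'$ of $\tilde x$ converge uniformly to $\lambda$, and they converge in $C^1$ away from the hyperplanes $\tilde x_u\in L_u$. The field of Section \ref{index} has $\nu_u=0$ near these hyperplanes, so Lemma \ref{tame}(a) applies.
\end{proof}

\subsection{The Conley Index}

\begin{proof}[Proof of Theorem \ref{precise}(c)]
Write $a=\eta(x)+a'$, where $\int a'\wedge d\eta_u=0$ for all $u$. The Chern--Simons term is $\Phi_0(x)+\frac12\int a'\wedge da'$, where $\Phi_0(x)=-2\pi^2x^TMx$ is positive definite.

The convex function $\min_{x'\in\Omega}\Phi_0(x-x')$ has gradient $\nabla\Phi_0(x-x')$, where $x'$ is the minimizer. This gradient is normal to $\Omega$ at $x'$. Let $\Phi$ be the mollification of this function by an even bump function of small support. Then:
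\begin{itemize}
\item $\nabla\Phi(x)=\nabla\Phi_0(x-c(x))$, where $c:\mathbb{R}^n\to\Omega$ has bounded derivatives.
\item If $\pm\partial_u\Phi(x)>0$, then $c(x)$ is close to the face $x_u=Z_u^\pm$. In particular $\pm(Mc)_u\le-n$.
\item The critical set $\Omega_0$ of $\Phi$ is its set of minima, a compact subset of the interior of $\Omega$.
\end{itemize}
Replace $\Phi_0$ by $\Phi$ in the functional. This is one of the perturbations allowed in Section \ref{floer}. The critical points solve \eqref{sw} with $c=c(x)$, and they satisfy $\partial_u\Phi+\frac12\pi_u=0$. So whenever $\pi_u\ne0$, we have $|(Mc)_u|\ge n$ and $\pi_u(Mc)_u>0$. By Proposition \ref{nonlinear}, there are no irreducible critical points for large $W$. The reducible ones have $a'=0$ and $x\in\Omega_0$, and the functional is constant on them. So every bounded trajectory is constant, and $\SWF(Y,\s)$ is computed by a small neighborhood $\mathcal U$ of $\Omega_0$.

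Pass to the Coulomb slice, replacing each $\eta_u$ by its coclosed part. This conjugates $D_x$ by gauge transformations. Let $\nu$ be the field of Proposition \ref{linear}, plus a small multiple of $-x$. Then $\nu$ points strictly inward, and $\partial_\nu\Phi<0$ on $\Omega\setminus\Omega_0$. We make three successive deformations of the flow:
\begin{enumerate}
\item Deform the vector field linearly to the $L^2$-gradient of the functional on the slice.
\item Scale the term $a'$ in the Dirac operator to zero.
\item Move the $\eta_u$ slightly, into a finite sum of eigenspaces of $*d$.
\end{enumerate}
Each flow is gradient-like. If $\mathcal U$ is small, its critical set in $\mathcal U$ is still $\Omega_0$. Indeed, a nonzero spinor at a critical point would be close, after normalization, to $\ker D_x$. The derivative of the functional along $\nu$ would then be negative, by tameness. So $\mathcal U$ is isolating throughout.

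The finite-dimensional approximation is now a gradient flow of
\[
\Phi(x)+\tfrac12\int a'\wedge da'+\tfrac12\ip{H_x\Psi}{\Psi},
\]
where $H$ is tame and $T(H)\sim T(D)$ by Lemma \ref{tame}. Deform to a product metric. Since $\Phi_0$ is positive definite, the variable $a'$ contributes exactly the real sphere that is desuspended in the definition of $\SWF$.

In the variables $(x,\Psi)$, the functional strictly decreases along \eqref{flow} outside $\Omega_0\times\{0\}$. So we may deform linearly to that flow. Along it, $|\Psi|^2$ is strictly convex wherever $\Psi\ne0$. Hence the product of $\Omega$ with the unit ball is an isolating block, with exit set $\{|\Psi|=1,\ \ip{H_x\Psi}{\Psi}\le0\}\simeq\cN(H)$. The Conley index is $T(H)$.

By Proposition \ref{reduce}, $\SWF(Y,\s)\simeq\Sigma^{e\C}\cX(\Gamma,\s)$ for some rational $e$. This suspension shifts the normalized Euler characteristic of the dual by $e$. Lemma \ref{leray} and fact (2) of Section \ref{lattice} give $e=0$.
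\end{proof}

This proves Theorem \ref{main}. Explicitly, for every $\Gamma$, formula \eqref{dual} identifies $\HS(-Y,\s)$ in any bounded range of gradings with the cohomology of the semialgebraic space $\cN/\Pin$. The correction terms are determined by which monomials $Q^aV^b$ are nonzero in that cohomology ring.

\section{Applications and Further Developments}\label{sec3}

\subsection{Two Bad Vertices and the Neumann--Siebenmann Invariant}
Let $\s$ be self-conjugate, and write $\bar\mu=\bar\mu(Y,\s)$. The Gysin sequences of the $\Z/2$-spaces $S_i$ have derived groups $B'$ and $B''$. Conjecture 3.6 of \cite{Dai} asserts that, for two bad vertices, these agree with the groups $A'$ and $A''$ of $(-Y,\s)$.

Put $h_p(i)=\dim H^p(S_i)$. Let $r(i)$ be the number of $J$-invariant components of $S_i$ that do not contain $0$. Let $e(i)$ be $1$ if $i\le-\bar\mu$, and $0$ otherwise. Let $e'(i)$ be $1$ if $-\bar\mu-i$ is positive and odd, and $0$ otherwise. By fact (1) of Section \ref{lattice}, the next result contains Theorem \ref{two}.

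\begin{thm}\label{twoprecise}
Suppose that $H^p(S_i)=0$ for all $i$ and all $p\ge2$. Then $A'\cong B'$ and $A''\cong B''$ as graded groups, and
\[
\dim\HS_{-2i}(-Y,\s)=\frac{h_0(i)+r(i)+e(i)}2,\qquad\dim\HS_{-2i-1}(-Y,\s)=\frac{h_1(i)+r(i)}2+e'(i).
\]
The correction terms are $\alpha(-Y,\s)=\bar\mu$, $\beta(-Y,\s)=-[\delta_1]$ and $\gamma(-Y,\s)=-[\delta_0]$.
\end{thm}

\begin{proof}
By \eqref{dual}, we may use the Gysin sequence of the double cover $\PP\to\PP/j$. Its first differential is $1+j$. Its second differential $d_2$ takes the class of a cocycle $\omega$ to that of $(1+j)\omega'$, where $\omega'$ has coboundary $(1+j)\omega$. The same formulas hold for $S_i$, with $J$ in place of $j$.

The quotients in Lemma \ref{leray} have cohomology in disjoint pairs of consecutive degrees. So
\[
H^{2(i+d_0-1)+p}(\PP)\cong H^p(S_i)\qquad(p=0,1)
\]
equivariantly, and $A'\cong B'$. The maps $d_2$ from $p=1$ to $p=0$ also agree, since they are computed within one quotient. It remains to show that $d_2$ vanishes on the part of $A'$ with $p=0$.

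The derived couples of $S_i$ have no differentials after $d_2$, for degree reasons. By the localization theorem, they converge to the cohomology of the fixed set. This set is $\{0\}$ if $i\le-\bar\mu$, and is empty otherwise. So $B''$ has rank $e(i)$ at level $i$, and is generated by $1\in H^0(S_i)$. Consequently, the part of $A'$ with $p=0$ is spanned by $1$ and the image of $d_2$. The class $1$ corresponds to a power of the generator $U\in H^2(\C P^\infty)$. It is killed by $d_2$, by naturality, since $\C P^\infty$ has no odd cohomology. As $d_2^2=0$, this proves $A''\cong B''$.

At level $i$, the group $B'$ has rank $r(i)+e(i)$ for $p=0$, and hence rank $r(i)$ for $p=1$. So $\HS$ has $r(i)$ cyclic $\F[Q]$-summands of length two in gradings $-2i$ and $-2i-1$. It has one summand of length three with lowest grading $2\bar\mu+4b$ for each $b\ge0$. The rest of $\HM$ comes in pairs from summands of length one. This gives the dimension formulas.

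In particular, the image of $Q^2$ vanishes below grading $2\bar\mu$. On the other hand, Theorem \ref{precise}(b) gives $\ind\cH_0=d_0-\bar\mu$, so the fiber of $\cN$ over $0$ is equivalent to a quaternionic sphere of this complex dimension. Restricting to it shows that $Q^2V^b\ne0$ in all gradings $\ge2\bar\mu$. Hence $\alpha(-Y,\s)=\bar\mu$.

The class $V^b\in H^{4b}(\PP/j)$ has grading $-2i$, where $i+d_0-1=2b$. Thus $i+\bar\mu$ is odd. It lifts to $1\in H^0(S_i)$, so it is nonzero if $S_i\neq\emptyset$. If $S_i=\emptyset$, then $\PP$, and hence $\PP/j$, has no cohomology in degrees $\ge4b$. So $V^b\ne0$ exactly when $i\le\delta_0$, which gives $\gamma(-Y,\s)=-[\delta_0]$.

Finally, if $QV^b=0$, then $V^b$ is a transfer. So $1\in H^0(S_i)$ lies in the image of $1+J$, and $S_i$ has no invariant component. Conversely, suppose $S_i$ has no invariant component. Then neither does any higher level set, so $A'$ vanishes in cohomological degrees $\ge4b$. The image of $Q$ vanishes in those degrees as well. So $QV^b\ne0$ exactly when $i\le\delta_1$, which gives $\beta(-Y,\s)=-[\delta_1]$.
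\end{proof}

Thus, for two bad vertices, $\beta(-Y,\s)=\bar\mu$ if and only if no level set above $-\bar\mu$ has an invariant component. With one bad vertex this is automatic, since all components are acyclic, and we recover Theorems 1.2 and 1.3 of \cite{Dai}.

\begin{exmp}
Take two vertices of weight $-1$, each with leaves of weights $-2$ and $-3$, and join both to a vertex of weight $-13$. The Wu set consists of the five vertices not of weight $-1$, so $\bar\mu=(23-7)/8=2$. According to \cite[Example 3.5]{Dai}, the top level set $S_0$ has two components, which are interchanged by $J$. The set $S_{-1}$ has an invariant component. So $\delta_0=0$ and $\delta_1=-1$. Theorem \ref{two} gives $(\alpha,\beta,\gamma)(-Y)=(2,0,0)$, in agreement with the computation there.
\end{exmp}

\subsection{Further Developments}
Theorem \ref{precise} determines the spectrum for every negative-definite tree, but three questions remain.

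First, with three or more bad vertices we obtain the correction terms from the cohomology ring of $\cN/\Pin$. We have not found a closed formula for them in terms of the sets $S_i$ and the involution $J$ alone.

Second, a general lattice spectrum is proposed in \cite[Section 5.1]{DSS}. Our spectrum is also assembled from spheres according to the weight function. Outside the almost-rational case, we have not shown that the attaching maps agree with theirs.

Third, definiteness was used to choose the box $\Omega$ and the function $\Phi$, but not in the estimates of Section \ref{monopoles}. We expect a version of Theorem \ref{precise} for indefinite trees, with $\Omega$ replaced by a pair, but we do not prove one here.

\end{document}
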